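\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\DEF}[1]{\textsl{#1}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\ZZ}{\mathbb{Z}_2}
\newcommand{\torso}[2]{#1\langle #2\rangle}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step~#1: #2}}

\begin{document}

\title[The Structure Theorem with Optimal Vortices]{The Graph Minor Structure Theorem\\ with Optimal Vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{\textbf{MSC Classification}: 05C83, 05C10}

\begin{abstract}
In the graph minor structure theorem, the excluded minor does not embed in the surfaces that are used. We prove a corresponding statement for surfaces together with their vortices. Every graph in a proper minor-closed class $\C$ is a clique-sum of pieces that, apart from boundedly many apex vertices, are drawn in a surface with vortices such that \emph{every} graph drawn in the same surface, with each vortex thinner by one, belongs to $\C$. The loss of one is unavoidable. This determines the vortex width needed for each minor-closed class up to an absolute additive constant. For $K_t$-minor-free graphs the answer is $\frac23t+O(1)$, and it is attained with polynomially many apex vertices.
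\end{abstract}

\maketitle

\section{Introduction}
\label{sec:Intro}

Robertson and Seymour \cite{RS16} showed that every $H$-minor-free graph is a clique-sum of graphs that embed in a surface, except for some apex vertices and some vortices. The surface is one in which $H$ does not embed, so it explains why $H$ is absent. Nothing similar is asserted about the vortices, whose number and width are merely bounded. Joret and Wood \cite{JW} showed that $p$ vortices of width $w$ in a surface of Euler genus $g$ allow complete minors of order $\Theta(w\sqrt{g+p})$. With the known bounds \cite{KTW,GSW}, the vortices therefore leave room for graphs far larger than $H$.

We ask the following question: which surfaces, with how many vortices, and of which sizes, does a given minor-closed class actually need? We answer it up to an additive error of one in the size of each vortex.

The statement uses the following notation. A \DEF{type} is a tuple $\tau=(\Sigma;k_1,\dots,k_p)$, where $\Sigma$ is a surface, $p\geq0$, and each $k_i\geq2$ is an integer, called a \DEF{thickness}. Take a graph embedded in $\Sigma$ and pairwise disjoint cycles $F_i$, for some of the indices $i\in[1,p]$, each bounding a face that is a disc. Replace every vertex of $F_i$ by a non-empty clique of at most $k_i$ vertices, each inheriting all adjacencies of the vertex replaced. The resulting graph has \DEF{type $\tau$}. Let $\U(\tau)$ be the class of minors of graphs of type $\tau$, and let $\tau+1:=(\Sigma;k_1+1,\dots,k_p+1)$. These blown-up cycles are the model of a vortex used in \cite{JW}.

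\begin{theorem}
\label{thm:Main}
For every proper minor-closed class $\C$ there is an integer $a$ and a finite set $\mathcal T$ of types such that:
\begin{enumerate}[(i)]
\item $\U(\tau)\subseteq\C$ for every $\tau\in\mathcal T$, and
\item every graph in $\C$ is a clique-sum of graphs, each of which, after the deletion of at most $a$ vertices, is empty or belongs to $\U(\tau+1)$ for some $\tau\in\mathcal T$.
\end{enumerate}
Moreover, $\tau+1$ cannot be replaced by $\tau$, even for the class of $K_8$-minor-free graphs.
\end{theorem}

So in each piece, the surface and all the vortices are simultaneously justified by the class itself. The pieces are also almost embeddable in the usual sense, with vortices of width at most $2k_i+2$. Theorem~\ref{thm:Structure} states this, with a polynomial bound on the number of apex vertices.

Let $w(\C)$ be the least vortex width with which the structure theorem holds for $\C$, when the other parameters may take any bounded values. Let $\kappa(\C)$ be the largest $k$ such that $\U(\Sph;k)\subseteq\C$, where $\Sph$ is the sphere. If there is no such $k$, then by Theorem~\ref{thm:Main} no vortices are needed.

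\begin{corollary}
\label{cor:Width}
For every proper minor-closed class $\C$ containing $\U(\Sph;2)$,
$$2\kappa(\C)-5\leq w(\C)\leq 2\kappa(\C)+2\enspace.$$
For the $K_t$-minor-free graphs with $t\geq8$, we have $\kappa=\lfloor (t-2)/3\rfloor$. Hence their optimal vortex width is $\frac23t+O(1)$, and the upper bound holds with a number of apex vertices polynomial in $t$.
\end{corollary}

The closest earlier result is due to Thilikos and Wiederrecht \cite{Killing}, who proved that vortices can be dispensed with exactly when $\C$ excludes a shallow vortex grid. These grids lie in $\U(\Sph;2)$, so their structure theorem is the case of Theorem~\ref{thm:Main} in which no type has a vortex. The same authors studied which surfaces are needed \cite{Surfaces}. Our starting point is the polynomial structure theorem of Gorsky, Seweryn and Wiederrecht \cite{GSW}, in which the vortex width is a polynomial of large degree. We do not improve their number of apex vertices, and we do not determine its correct order.

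Section~\ref{sec:Definitions} collects definitions and tools, and Section~\ref{sec:Channels} contains the main lemmas. The structure theorem is proved in Section~\ref{sec:Structure}, and its optimality in Section~\ref{sec:Constructions}.

\section{Definitions and Preliminaries}
\label{sec:Definitions}

Graphs are finite. See \cite{Diestel} for minors, models and tree decompositions, and \cite{MT} for graphs on surfaces. We write $N(K)$ for the set of vertices outside $K$ with a neighbor in $K$.

For $U\subseteq V(G)$, let $\torso{G}{U}$ be the graph on $U$ in which two vertices are adjacent if $G$ has a path between them with no internal vertex in $U$. The \DEF{torso} of a bag $U$ in a tree decomposition is obtained from $G[U]$ by turning the intersection of $U$ with each neighboring bag into a clique. It contains $\torso GU$, and $G$ is a clique-sum of its torsos.

A \DEF{cylindrical grid} is the Cartesian product of a cycle and a path. The copies of the cycle are its \DEF{rings}, numbered from the inside, and the copies of the path are its \DEF{columns}.

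A curve in a surface is \DEF{normal} for an embedded graph if it meets the graph only in vertices. The \DEF{representativity} of an embedding is the least number of vertices on a non-contractible closed normal curve.

A \DEF{vortex} is a graph with a cyclic sequence of vertex sets, called \DEF{bags}, such that each edge lies in a bag and the bags containing any given vertex form a non-empty interval. Some vertices, forming the \DEF{perimeter}, are assigned to distinct bags that contain them. The \DEF{width} is the maximum size of a bag minus $1$. We allow bags with no assigned vertex; this changes the width by at most one compared with \cite{JW}.

An \DEF{almost embedding} of $G$ in $\Sigma$ consists of a graph $G_0$ embedded in $\Sigma$ and disjoint vortices $G_1,\dots,G_p$ with $G\subseteq G_0\cup\dots\cup G_p$, where $G_i$ meets $G_0$ exactly in its perimeter. We require that the embedding extends to the graph $\Gamma$ obtained from $G_0$ by adding, for each $i$, a vertex whose neighbors in rotation order are the perimeter vertices of $G_i$ in their cyclic order. These new vertices are the \DEF{hubs}.

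We use the following known results.

\begin{theorem}[\cite{GSW}]
\label{thm:GSW}
There is a polynomial $d$ such that every $K_n$-minor-free graph has a tree decomposition in which each torso, after the deletion of at most $d(n)$ vertices, has an almost embedding whose Euler genus, number of vortices and vortex widths are at most $d(n)$.
\end{theorem}

\begin{theorem}[\cite{GSW} for (i); \cite{CC,RST} for (ii)]
\label{thm:Universal}
There is a polynomial $e$ such that the following hold for every $n$-vertex graph $H$.
\begin{enumerate}[(i)]
\item If $H$ embeds in a surface $\Sigma\neq\Sph$, then $H$ is a minor of every graph embedded in $\Sigma$ with representativity at least $e(n)$.
\item If $H$ is planar, then $H$ is a minor of every graph with treewidth at least $e(n)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{Seymour,Thomassen}]
\label{thm:TwoPaths}
Let $a,b,a',b'$ be distinct vertices of a graph $J$ that has no disjoint $a$--$a'$ and $b$--$b'$ paths. Then there is a set $W\supseteq\{a,b,a',b'\}$ such that each component of $J-W$ has at most three neighbors, and $\torso JW$ can be drawn in a disc with $a,b,a',b'$ on the boundary in this order.
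\end{theorem}

\begin{theorem}[\cite{Apaths}]
\label{thm:Apaths}
Let the edges of a graph have weights in $\ZZ$, and let $T$ be a set of vertices of degree $1$. Then there are $j$ disjoint paths of weight $1$ with both ends in $T$, or some set of at most $2j-2$ vertices meets all such paths.
\end{theorem}

\begin{theorem}[\cite{MSTW}]
\label{thm:Untangle}
There is a constant $c\geq1$ with the following property. Consider a system of $x$ disjoint arcs and a system of $y$ disjoint arcs in a compact surface, all with their ends on the boundary. Then some homeomorphism that fixes the boundary pointwise maps the second system to one that crosses the first at most $c(x+y)^4$ times.
\end{theorem}

The section ends with three routine lemmas.

\begin{lemma}
\label{lem:Triangle}
Let $G'$ be obtained from $G$ by deleting a connected subgraph $K$ with $|N(K)|\leq3$ and making $N(K)$ a clique. Then every triangle-free minor of $G'$ is a minor of $G$.
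\end{lemma}

\begin{proof}
If a branch set contains two vertices of $N(K)$, then add $K$ to it. Otherwise the model uses at most two edges inside $N(K)$. These have a common end, and we add $K$ to the branch set of that end.
\end{proof}

\begin{lemma}
\label{lem:Cellular}
Let $\Gamma$ be embedded in $\Sigma$, and let $X$ and $Z\neq\emptyset$ be disjoint sets of vertices. Suppose that every simple closed curve meeting $\Gamma$ only in $X$ bounds a disc disjoint from $Z$. Then some component of $\Gamma-X$ contains $Z$ and is $2$-cell embedded.
\end{lemma}

\begin{proof}
Let $\Gamma'$ be a component of $\Gamma-X$ that meets $Z$, and let $\gamma$ be a boundary curve of a thin neighborhood of $\Gamma'$. The only edges crossed by $\gamma$ go from $\Gamma'$ to $X$. Push each crossing along its edge into $X$. The resulting curve splits into simple closed curves that meet $\Gamma$ only in $X$. Hence $\gamma$ is contractible in $\Sigma\setminus Z$, and bounds a disc there. This disc cannot contain $\Gamma'$. So every face of $\Gamma'$ is a disc disjoint from $Z$.
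\end{proof}

\begin{lemma}
\label{lem:Annulus}
Let $F$ be a graph with at most $M$ vertices and at most $M$ edges, drawn in an annulus and meeting the boundary in pairwise non-adjacent vertices of degree $1$. Take a cylindrical grid with $(M+1)^2$ rings and more than $M$ columns. Assign the vertices on the outer boundary to distinct vertices of the outermost ring, respecting the cyclic order. Then the grid has an $F$-model in which these vertices lie in the corresponding branch sets, and the branch sets of the vertices on the inner boundary meet the innermost ring in their cyclic order.
\end{lemma}

\begin{proof}
Collapse each boundary to a vertex, and add auxiliary edges to obtain a $2$-connected plane graph. Take an $st$-numbering from the outer to the inner boundary vertex. Each initial and each final segment of it induces a connected subgraph. So the edges leaving an initial segment are cyclically ordered, and adding the next vertex $v$ replaces an interval of these edges by the edges from $v$ to later vertices.

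Build the model from the outside in, ignoring auxiliary edges. The edges leaving the current segment run along distinct columns. To add $v$, slide these paths along rings, one ring for each, until all free columns are next to the interval of $v$. On one further ring, take the segment covering this interval and the free columns as the branch set of $v$, and start its outgoing edges there. Each vertex costs at most $M+1$ rings.
\end{proof}

\section{Channels and Cylinders}
\label{sec:Channels}

This section studies a stretch of a vortex together with the paths that run alongside it. Either $k$ paths can be permuted in it, or it has thickness $k$. Many stretches of the first kind can simulate every vortex of thickness $k$.

A \DEF{channel of order $s$} is a graph $J$ with disjoint paths $R_1,\dots,R_s$, where $R_i$ has distinct ends $x_i$ and $y_i$, such that $x_1x_2\dots x_s$ and $y_1y_2\dots y_s$ are paths. For $k\geq2$, a \DEF{$k$-twist} is a set of $k$ disjoint paths from $\{x_1,\dots,x_s\}$ to $\{y_1,\dots,y_s\}$, such that the path whose start has the largest index is not the path whose end has the largest index. By discarding other paths, a $k$-twist contains a $j$-twist for each $j\in[2,k]$.

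A \DEF{$k$-strip} on a path $R$ is a graph obtained as follows.
\begin{itemize}
\item Take a graph $J_0$ drawn in a disc whose boundary contains $R$ and a disjoint path $v_0v_1\dots v_t$.
\item Take $k$-sets $S_0,\dots,S_t$ with $S_j\cap V(J_0)=\{v_j\}$, such that the sets containing any given vertex are consecutive.
\item For some indices $j$, choose distinct vertices $o_j\notin\{v_0,\dots,v_t\}$ such that $v_{j-1}v_jo_j$ bounds a face of $J_0$.
\item For each $j\in[1,t]$, add a clique on $S_{j-1}\cup S_j\cup\{o_j\}$, omitting $o_j$ if it was not chosen.
\end{itemize}
Note that a $1$-strip is just the plane graph $J_0$.

\begin{lemma}
\label{lem:Strip}
Let $k\geq1$, and let $J$ be a channel of order $s\geq k+2$ with no $\max\{k,2\}$-twist. Suppose that
\begin{equation}
\label{eq:Tight}
\text{every path in $J-V(R_{s-1})$ with both ends on $R_s$ is a subpath of $R_s$.}
\end{equation}
Then $\torso JW$ is a subgraph of a $k$-strip on $R_s$, for some $W\supseteq V(R_s)$.
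\end{lemma}

\begin{proof}
By \eqref{eq:Tight}, a component of $J-V(R_s)$ that does not contain $R_{s-1}$ has at most one neighbor. Such components can be left out of $W$ and ignored. So assume that $J-V(R_s)$ is connected.

Let $X:=\{x_1,\dots,x_k\}$ and $Y:=\{y_1,\dots,y_k\}$. Consider disjoint $X$--$Y$ paths $P_1,\dots,P_k$ that avoid $R_{k+1},\dots,R_s$, where $P_i$ starts at $x_i$. Let $O$ be the vertex set of the component of $J-V(P_1\cup\dots\cup P_k)$ that contains $R_{k+1},\dots,R_s$. Choose the paths so that $O$ is maximal. If a vertex of $N(O)$ were on $P_i$ with $i<k$, then diverting $P_i$ through $O$ to $y_s$ would give a $k$-twist. So $N(O)\subseteq V(P_k)$. Since $x_k,y_k\in N(O)$, the path $P_k$ ends at $y_k$.

\smallskip\emph{The plane part.} Let $P$ be the path with vertex set $N(O)$, in the order given by $P_k$. Let $J_1$ consist of $P$ and all edges of $J$ with an end in $O$. Both $J_1-V(P)$ and $J_1-V(R_s)$ are connected. Disjoint $x_k$--$y_s$ and $x_s$--$y_k$ paths in $J_1$ would give, with $P_1,\dots,P_{k-1}$, a $(k+1)$-twist in $J$. So Theorem~\ref{thm:TwoPaths} applies to $x_k,x_s,y_s,y_k$. Let $W_1$ be a smallest set satisfying its conclusion. Every triangle in the drawing of $\torso{J_1}{W_1}$ bounds a face, since vertices inside it could be removed from $W_1$.

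The vertices of $W_1$ on $P$ and on $R_s$ form paths $P'=v_0\dots v_t$ and $R'$ in the drawing. Deleting either path leaves a connected graph, so every vertex lies in the closed region between them. Below, a \emph{piece} is a component of $J_1-W_1$. Every piece has a neighbor in $O$, since $O$ is connected and each vertex of $P$ has a neighbor in $O$.

Suppose that a piece $K$ has two neighbors $u,v$ on $R_s$. The paths $P$ and $x_k\dots x_{s-1}R_{s-1}y_{s-1}\dots y_k$ avoid $R_s$ and have their ends in $W_1$. Since $|N(K)|\leq3$, neither meets $K$. By \eqref{eq:Tight}, the vertices $u,v$ are consecutive on $R'$, the piece $K$ contains the vertices of $R_s$ between them, and each component of $K-V(R_s)$ has at most one neighbor on $R_s$. In particular, $R'$ has no chords.

A chord $uv$ of $P'$ comes from a piece with a third neighbor $o\in O$. Since the triangle $uvo$ bounds a face, the chord is on the same side of $P'$ as $o$. Thus the whole drawing lies in a disc with $P'$ and $R'$ on its boundary.

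A piece that meets $P$ has exactly three neighbors: two consecutive vertices $v_{j-1},v_j$ of $P'$ and a vertex $o_j\in O$. Call this piece $K_j$. Suppose that $o_i=o_j$ with $i<j$. Then we could remove from $W_1$ the vertices $v_i,\dots,v_{j-1}$ and everything inside the cycle $o_iv_{i-1}\dots v_j$, contradicting minimality. So the $o_j$ are distinct.

Now restore the missing vertices of $R_s$. For each piece $K$ with neighbors $u,v$ on $R_s$, replace the edge $uv$ by the $u$--$v$ subpath of $R_s$. If $K$ has a third neighbor $w$, join the restored vertices to $w$ inside the face $uvw$. Let $J_0$ be the resulting plane graph. Each $v_{j-1}v_jo_j$ still bounds a face.

\smallskip\emph{The sets $S_j$.} By the maximality of $O$, there are no $k$ disjoint $X$--$Y$ paths in $J-O-v_j$. By Menger's theorem, $J-O$ has a separation $(A_j,B_j)$ of order $k$ with $X\subseteq A_j$, $Y\subseteq B_j$ and $v_j\in A_j\cap B_j$. We may take $A_0=X$ and $B_t=Y$. Each such separator has exactly one vertex on each $P_i$. For $j=1,\dots,t$ in turn, replace $(A_j,B_j)$ by $(A_{j-1}\cup A_j,B_{j-1}\cap B_j)$. The new separator takes on each $P_i$ the later of the two old vertices, so it has size $k$ and contains $v_j$. The separations are now nested. Let $S_j:=A_j\cap B_j$ and $W:=V(J_0)\cup S_0\cup\dots\cup S_t$.

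The neighbors of $(A_j\cap B_{j-1})\setminus(S_{j-1}\cup S_j)$ in $O$ lie in $V(K_j)\cup\{o_j\}$, and there are none if $K_j$ does not exist. So this set and $K_j$ together have all their neighbors in $S_{j-1}\cup S_j\cup\{o_j\}$. Every other component of $J-W$ lies in a piece, and its neighbors form a clique of $J_0$. Finally, each edge of $J[W]$ is in $J_0$ or inside some $S_{j-1}\cup S_j$. Hence $W$ is as required.
\end{proof}

For the rest of this section fix $n\geq2$, and let $s:=n+2$. For $k\in[2,n]$, a \DEF{$k$-cylinder} is obtained from a cylindrical grid with at least $2s$ rings as follows. Between every two consecutive columns, replace the edges of the first $s$ rings by a channel of order $s$ that has a $k$-twist. The paths $x_1\dots x_s$ and $y_1\dots y_s$ of the channel are the initial segments of the two columns. The channels need not be isomorphic.

The next proof views disjoint paths as moving tokens, as in \cite{FKMPW}.

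\begin{lemma}
\label{lem:Tokens}
Let $c_1,\dots,c_t$ be columns of a $k$-cylinder, in this order and pairwise at least $3s^2$ apart, each with a label in $[1,k]$. Then the part of the cylinder from $c_1$ to $c_t$, up to ring $2s$, contains $k$ disjoint connected subgraphs such that the $i$-th contains the vertex on ring $2s$ of each column labeled $i$.
\end{lemma}

\begin{proof}
Move $k$ tokens along the rings, tracing disjoint paths. The \emph{rank} of a token is its position counted from the inside. At rest the tokens occupy rings $1,\dots,k$. They can be moved from rest to any $k$ of the first $2s$ rings, or back, in $k$ columns without changing their ranks.

A \emph{round} takes $2k+2$ columns, with a channel in the middle. In a round we may do nothing. Alternatively, for any $j\in[2,k]$, we may send the tokens of ranks $1,\dots,j$ through a $j$-twist of the channel, while the others pass on rings beyond $s$. This applies a permutation $\sigma_j$ to the ranks, with $\sigma_j(j)<j$. So $\sigma_2,\dots,\sigma_k$ generate a transitive group, and no proper non-empty set of ranks is invariant under all of them. Hence the set of ranks that a given token can reach grows in each round until it is $[1,k]$.

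Thus there is room to give the required token rank $k$ before each labeled column. That column then joins its path to ring $2s$.
\end{proof}

We now connect cylinders across a surface. Let $\Gamma$ be embedded in a surface $\Sigma$ of Euler genus $g$, let $Z$ be a set of $p\geq1$ pairwise non-adjacent vertices, and let $m:=g+p-1$. Remove a small open disc around each vertex of $Z$. This gives a surface $\Sigma^\circ$ with $p$ boundary curves, called \DEF{cuffs}. Each edge at $Z$ now ends at a vertex of degree $1$ on a cuff, called a \DEF{terminal}. A \DEF{link} is a path between two terminals. Two disjoint links are \DEF{parallel} if they bound a disc together with two segments of cuffs. An \DEF{$L$-frame} consists of $m$ bundles of $L$ parallel links, all disjoint, such that cutting $\Sigma^\circ$ along one link from each bundle leaves a disc.

\begin{lemma}
\label{lem:Frame}
Suppose that every simple closed normal curve that avoids $Z$ and contains at most $42m^3L$ vertices bounds a disc disjoint from $Z$. Then there is an $L$-frame.
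\end{lemma}

\begin{proof}
Assume that $m\geq1$, as otherwise $\Sigma^\circ$ is a disc. Each link $P$ has a class $[P]$ in the $m$-dimensional space $V:=H_1(\Sigma^\circ,\partial\Sigma^\circ;\ZZ)$. Disjoint links with non-zero classes fall into at most $3m$ parallel classes, by Euler's formula.

First we claim that for each non-zero linear form $\varphi$ on $V$, there are $21m^3L$ disjoint links that are \emph{odd}, meaning that $\varphi([P])=1$. The form $\varphi$ can be expressed by edge weights. If the claim fails, then by Theorem~\ref{thm:Apaths} a set $X$ of fewer than $42m^3L$ vertices meets all odd links. We may replace terminals in $X$ by their neighbors. By Lemma~\ref{lem:Cellular}, every class in $V$ is a sum of links and cycles that avoid $X$. So some odd cycle $D$ avoids $X\cup Z$. Two disjoint paths from $D$ to terminals, avoiding $X$, would give two links whose classes differ by $[D]$, one of them odd. Hence $X$ and one further vertex $v\notin Z$ separate $D$ from $Z$. By Lemma~\ref{lem:Cellular} for $X\cup\{v\}$, the cycle $D$ lies in a disc, and so is not odd. This proves the claim.

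Take a largest family of disjoint links, colored with $3mL$ colors, such that the classes of the links of each color are linearly independent. It has at most $3m^2L$ members. Suppose that some color, say red, does not span $V$. Apply the claim to a form that vanishes on the red links. We obtain a set $\mathcal Q$ of $7m^2L$ disjoint parallel links, whose common class $q$ is independent of the red classes. Among all largest families in which $q$ is independent of the red classes, choose $\mathcal P$ with the fewest edges outside the links of $\mathcal Q$.

Some $Q\in\mathcal Q$ shares no end with a member of $\mathcal P$. It meets a member of $\mathcal P$, as otherwise it could be added in red. Follow $Q$ from an end to its first vertex $v$ on some $P\in\mathcal P$. Continuing along $P$ in either direction gives links $P'$ and $P''$ with $[P']+[P'']=[P]$. One of them can replace $P$ without violating independence. The discarded part of $P$ starts at $v$ and ends outside $Q$, so it has an edge that is in no link of $\mathcal Q$. This contradicts the choice of $\mathcal P$.

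So each color is a basis of $V$. Fewer than $3mL$ links of the family lie in parallel classes of size less than $L$, so some color uses no such link. Its $m$ links do not separate $\Sigma^\circ$, being independent. Cutting along them gives Euler characteristic $1$, and hence a disc. Their parallel classes contain an $L$-frame.
\end{proof}

\begin{lemma}
\label{lem:Minors}
Let $L\geq c(m+n^2)^4$ and $M:=3(L+n^2)$. Let $G$ be the union of an $L$-frame, whose links have length at least $3$, and disjoint graphs $\Lambda_1,\dots,\Lambda_p$ that meet the frame only in terminals. Suppose that $\Lambda_i$ is a $k_i$-cylinder with $2s+(M+1)^2$ rings. Suppose also that the $i$-th cuff has more than $M$ terminals, and that they lie on the outermost ring of $\Lambda_i$, in the same cyclic order and at least $3s^2$ columns apart. Then every graph $H$ of type $(\Sigma;k_1,\dots,k_p)$ with at most $n$ vertices is a minor of a triangle-free minor of $G$.
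\end{lemma}

\begin{proof}
As in \cite[Lemma~4.1]{JW}, we draw the edges of $H$ in the surface. Put the $i$-th cuff inside the face bounded by $F_i$, or anywhere if $F_i$ is absent. Replace each edge of the underlying embedded graph by parallel copies, one for each corresponding edge of $H$. Prolong the copies that end at a vertex of $F_i$ to distinct points of the cuff, called \emph{ports}. Draw the edges inside each clique as short arcs between further ports. Label each port by the vertex of $H$ that it represents. Then $H$ is drawn in $\Sigma^\circ$ without crossings, and the ports of each clique are consecutive.

Enclose each bundle of the frame in a band. The part of $\Sigma^\circ$ outside the bands and thin collars of the cuffs is a disc $D$. We may assume that the drawing of $H$ avoids $D$. Take one arc across each band, with its ends on $D$ and avoiding the vertices of $H$. Remove $D$ and small discs around the vertices of $H$, and apply Theorem~\ref{thm:Untangle}. We may thus assume that the edges of $H$ cross these $m$ arcs at most $L$ times.

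The arcs cut $\Sigma^\circ\setminus D$ into $p$ annuli. The $i$-th annulus has the ports of the $i$-th cuff on its inner boundary, and copies of crossing points on its outer boundary. After subdividing edges, the graph drawn in it has at most $M$ vertices and at most $M$ edges. Assign the crossing points in each band to links of the bundle, in order. Apply Lemma~\ref{lem:Annulus} to the rings of $\Lambda_i$ beyond ring $2s$ and the columns of the terminals. The links reconnect the edges that were cut. It remains to connect the ports with equal labels. This is done by Lemma~\ref{lem:Tokens}, applied separately to the ports of each clique.

The model uses each channel only for disjoint paths between its two columns. Contract these paths to edges and delete what is unused. Consecutive columns are then joined by matchings, so this minor is triangle-free.
\end{proof}

Note that in this model every branch set contains a vertex of a column.

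\section{Proof of Structure Theorem}
\label{sec:Structure}

Here we prove the following quantitative result.

\begin{theorem}
\label{thm:Structure}
There is a polynomial $f$ such that every $K_n$-minor-free graph $G$ has a tree decomposition with the following property. For each torso $T$ with more than $f(n)$ vertices, there is a set $A$ of at most $f(n)$ vertices and a type $\tau=(\Sigma;k_1,\dots,k_p)$ such that:
\begin{enumerate}[(a)]
\item $T-A\in\U(\tau+1)$, and $T-A$ has an almost embedding in $\Sigma$ with $p$ vortices of widths at most $2k_1+2,\dots,2k_p+2$;
\item every graph of type $\tau$ with at most $n$ vertices is a minor of $G$.
\end{enumerate}
\end{theorem}

We first deduce parts (i) and (ii) of Theorem~\ref{thm:Main}. Let $K_t\notin\C$ with $t\geq3$. If some thickness in $\tau$ is at least $t$, or the Euler genus is at least $t^2$, then $K_t$ has type $\tau$. If $p\geq t^2$, take the $t\times t$ grid, hang a triangle on each vertex, and double each grid vertex. This graph has type $\tau$ and $4t^2$ vertices, and it has a $K_t$ minor \cite[Lemma~4.3]{JW}. So, for $n\geq4t^2$ and $G\in\C$, all types satisfying (b) come from one finite list. Choose $n$ so large that every listed type $\tau$ with $\U(\tau)\not\subseteq\C$ has a graph outside $\C$ with at most $n$ vertices. Then (b) implies $\U(\tau)\subseteq\C$, as required.

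Theorem~\ref{thm:Structure} follows from a local version. Given a set $Y$ of vertices, a connected subgraph is \DEF{heavy} if it contains more than half of $Y$.

\begin{lemma}
\label{lem:Local}
There is a polynomial $\theta=\theta(n)$ with the following property. For every $K_n$-minor-free graph $G$ and every $Y\subseteq V(G)$, there is a set $U^*\subseteq V(G)$ such that:
\begin{itemize}
\item each component of $G-U^*$ has at most $\theta$ neighbors and is not heavy;
\item $|U^*|\leq\theta$, or $T=\torso G{U^*}$ satisfies (a) and (b) for some type and some set of at most $\theta$ vertices.
\end{itemize}
\end{lemma}

\begin{proof}
Let $d:=d(n)$ and $s:=n+2$, and define
\begin{gather*}
L:=\lceil c(3d+n^2)^4\rceil,\qquad M:=3(L+n^2),\qquad \ell:=42(3d)^3L+e(n^2),\\
b:=3s^2(\ell+M+1),\qquad \rho:=2s+(M+1)^2+3,\\
h:=\rho+\ell+1,\qquad r:=2h.
\end{gather*}
Each set of deleted vertices constructed below has size bounded by a polynomial in these numbers. We take $\theta$ to exceed $e(n)$ and twice each of these bounds.

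We may assume that $G-X$ has a heavy component whenever $|X|\leq\theta$, as otherwise $U^*:=X$ suffices. So $G$ has treewidth at least $\theta$. By Theorem~\ref{thm:Universal}(ii), statement (b) holds for the type $(\Sph)$. In particular $n\geq5$.

\step{1}{A simplest almost embedding.}
This step is the usual argument of cutting along short curves; compare \cite{RS17,DKMW}. A \emph{layout} consists of sets $A\subseteq U\subseteq V(G)$, such that no component of $G-U$ is heavy, and an almost embedding of $\torso GU-A$ with vortices of width at most $d$. Let $g$ be the Euler genus of its surface $\Sigma$, let $p$ be the number of vortices, and let $\mu:=2g+p$. We require that
$$\mu\leq3d\qquad\text{and}\qquad|A|\leq d+(3d-\mu)(r+2d+2)\enspace.$$
Some bag of the decomposition in Theorem~\ref{thm:GSW} leaves no heavy component, so a layout exists. Choose one with $\mu$ minimum, and then with $|U|$ minimum. Discard all vertices and edges that are not in $\torso GU-A$. Let $G_0$ be the embedded part, and let $\Gamma$ be $G_0$ with its hubs. If $\mu=0$, then $U^*:=U$ suffices, with type $(\Sph)$. So assume that $\mu>0$.

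For $X\supseteq A$ with $|X|\leq\theta$, let $\beta(X)$ be the set of vertices of $U$ in the heavy component of $G-X$. It is non-empty, it is connected in $\torso GU-X$, and it decreases as $X$ increases.

The \emph{length} of a normal curve $\gamma$ is the number of vertices of $G_0$ on it. Let $S(\gamma)$ consist of these vertices and, for each angle at a hub used by $\gamma$, the bag of the perimeter vertex preceding that angle (any bag, if the perimeter is empty). Deleting such a bag cuts the vortex open at that angle. We claim:
\begin{enumerate}[(L1)]
\item No normal arc of length at most $r$ joins two hubs.
\item Every simple closed normal curve $\gamma$ of length at most $r$ bounds a disc that has no hub in its interior and contains no vertex of $\beta(A\cup S(\gamma))$.
\end{enumerate}
Here the vertices of a vortex are counted on the side of $\gamma$ where their bags are.

To prove these, add $S(\gamma)$ to $A$; this adds at most $r+2d+2$ vertices. If $\gamma$ joins two hubs, with no hub in between, then merge the hubs along $\gamma$ and concatenate the two opened vortices. This decreases $\mu$, which proves (L1). So a curve as in (L2) contains at most one hub. Cut $\Sigma$ along it and cap the holes, splitting that hub and its vortex in two. If $\gamma$ is non-separating, then $\mu$ decreases. Otherwise $\beta(A\cup S(\gamma))$ lies on one side, and we discard the other side from $U$. This leaves no heavy component outside. It decreases $\mu$, unless the discarded side is a disc with no hub in its interior. This proves (L2).

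By the minimality of $U$, the disc in (L2) has no vertex in its interior when $\gamma$ has length $0$ or follows a triangle of $G_0$. So if $p\geq1$, then $\Gamma$ is $2$-cell embedded by Lemma~\ref{lem:Cellular}. Also $G_0$ has no $K_4$ subgraph, since its four triangles would bound discs covering $\Sigma$, giving $\mu=0$.

\step{2}{Rings and sectors.}
Fix a hub $z$. The \emph{distance} of a vertex from $z$ is the least length of a normal arc between them. Call the layout \emph{spherical} if $\Sigma=\Sph$ and $p=1$. In that case, let $K$ be a component of the subgraph of $G_0$ induced by the vertices at distance more than $h$, to be chosen below, and let $\Sigma'$ be $\Sigma$ minus a point of $K$. Otherwise let $\Sigma'$ be $\Sigma$ minus the hubs other than $z$.

We define closed discs $\Delta_1\subset\dots\subset\Delta_h$ in $\Sigma'$, starting with $\Delta_0:=\{z\}$. Consider the union of $\Delta_{j-1}$ and the closed faces that meet it. By (L1) and the definition of $K$, it lies in $\Sigma'$. Its closed curves are generated by normal curves of length at most $2j$. These are contractible in $\Sigma'$, by (L2) or because $\Sigma'$ is a plane. So the union lies in a disc in $\Sigma'$. Let $\Delta_j$ be obtained by filling in its holes. The discs $\Delta_j$ are bounded by disjoint cycles $C_j$, and
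\begin{equation}
\label{eq:Rings}
\text{each edge of $C_j$ lies on a face that meets $\Delta_{j-1}$.}
\end{equation}
By (L1), the discs of different hubs are disjoint.

Join each vertex of $C_j$ through such a face to a vertex of $C_{j-1}$ (or to $z$), using one target corner in each face. This gives non-crossing normal arcs $\gamma_0,\gamma_1,\dots,\gamma_w=\gamma_0$ of length $h$ from the consecutive vertices of $C_h$ to $z$. We call them \emph{rays}; they may merge. Let $S_i:=S(\gamma_i)$. We view $\Delta_h$ as cut open along $\gamma_0$.

For $i<j$, the \emph{sector} $[i,j]$ is the part of $\Delta_h$ between $\gamma_i$ and $\gamma_j$. It is \emph{elementary} if $j=i+1$. Let $I[i,j]$ be the set of vertices outside $S_i\cup S_j$ that lie in this sector or in the corresponding bags of the vortex. In $\torso GU-A$, a vertex of $I[i,j]$ that is not on $C_h$ has all its neighbors in $I[i,j]\cup S_i\cup S_j$. We claim that we may assume:
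\begin{enumerate}[(L1)]
\setcounter{enumi}{2}
\item $\beta(A\cup S_i\cup S_{i+1})$ avoids $I[i,i+1]$, for every $i$.
\end{enumerate}
If the layout is not spherical, apply (L2) to the curve formed by the two rays, up to their first common point, and an arc alongside an edge of $C_h$. The side that contains the exterior of $\Delta_h$ is not a disc without hubs. So (L3) holds.

Now let the layout be spherical, and suppose that no choice of $K$ satisfies (L3). This includes the case that there is no $K$. Then each $K$ avoids $\beta(A\cup X_K)$ for some set $X_K$ of at most $2(h+d+1)$ vertices. Contract each $K$ to a vertex in $\torso GU-A$. In the plane part, add a cycle around $z$ with one vertex for each bag, passing through the perimeter vertices. The plane part is then $O(h)$-outerplanar, and so has treewidth $O(h)$. Substituting the bags for the vertices of this cycle shows that the whole contracted graph has treewidth $O(dh)$. The sets $\beta(X)$ with $|X|\leq\theta/2$ are connected and pairwise intersect. So some bag $B$ of an optimal tree decomposition meets the images of all of them. Let $X$ consist of $A$, the uncontracted vertices of $B$, and the sets $X_K$ for the contracted ones. Then $\beta(X)$ avoids $B$, a contradiction. This proves (L3).

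\step{3}{The thickness of each vortex.}
Obtain $G'$ from $G-A$ by deleting each component of $G-U$ that has at most three neighbors in $U\setminus A$, and making these neighbors a clique. By Lemma~\ref{lem:Triangle}, each triangle-free minor of $G'$ is a minor of $G$. The neighbors of a remaining component form a clique of size at least $4$ in $\torso GU-A$. As $G_0$ has no $K_4$, this clique has an edge in a vortex. So it lies in that vortex and its disc $\Delta_2$. Hence $G'$ contains every edge of $G_0$ with an end outside the discs $\Delta_2$.

Fix a vortex. A sector is \emph{porous} if it contains a path of $G_0$ from $C_3$ to $C_h$ that avoids its two rays. A sector containing no edge of $C_3$ is not porous. Every other sector $[i,j]$ has a channel of order $s$, defined as follows.
\begin{itemize}
\item For $a\in[1,s]$, the path $R_a$ is the segment of $C_{a+2}$ in the sector.
\item The other vertices are those of $I[i,j]$ that lie in $\Delta_{s+2}$ or in the vortex, together with the components of $G'-U$ adjacent to them.
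\item The edges are those of the paths $R_a$, the new edges $x_ax_{a+1}$ and $y_ay_{a+1}$, and all other edges of $G'$ between these vertices, except those drawn outside $\Delta_{s+2}$ and those with both ends on the rays.
\end{itemize}
By \eqref{eq:Rings}, this channel satisfies \eqref{eq:Tight}.

The vortex is \emph{$k$-rich} if there are $2b+1$ consecutive sectors that alternately are porous and have a channel with a $k$-twist, starting with a porous one. Let $\kappa$ be the largest $k\in[2,n]$ for which the vortex is $k$-rich, and let $\kappa:=1$ if there is none. The vortex is \emph{active} if $\kappa\geq2$. Let $\tau$ be the type consisting of $\Sigma$ and the values $\kappa$ of the active vortices.

\step{4}{Proof of (b).}
Consider an active vortex and its $2b+1$ sectors. In each porous one, consecutive cycles among $C_3,\dots,C_h$ are joined by a path lying between them, which we call a \emph{rung}. For $j\in[3,\rho-1]$, contract the segment of $C_j$ in each porous sector to a vertex. Here the last and first porous sectors, with everything between them, are treated as one. The rungs then form $b$ columns, and supply the edges $x_ax_{a+1}$ and $y_ay_{a+1}$ of the channels. We obtain a $\kappa$-cylinder with $2s+(M+1)^2$ rings as a minor of $G'$. These minors are disjoint for different vortices.

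Form $\Gamma^\circ$ from $\Gamma$ by deleting the interior of every disc $\Delta_\rho$. For each active vortex, select every $3s^2$-th column, and add a new hub adjacent to the ends on $C_\rho$ of the rungs leaving these columns. There are $\ell+M+1$ such ends, and they are joined to $C_h$ by disjoint paths of $\Gamma^\circ$ within the porous sectors. Let $Z$ be the set of new hubs.

Let $\gamma$ be a simple closed normal curve for $\Gamma^\circ$ that avoids $Z$ and has length at most $\ell$. If $\gamma$ avoids all discs $\Delta_\rho$, then it bounds a disc disjoint from $Z$ by (L2). Otherwise it stays inside some $\Delta_h$, since $h-\rho>\ell$, and bounds a disc there. This disc contains no hub, since $\gamma$ cannot meet all the paths from the hub to $C_h$. So $\gamma$ bounds a disc disjoint from $Z$ in both cases.

If $Z\neq\emptyset$, then Lemma~\ref{lem:Frame} gives an $L$-frame, in which the selected rungs play the role of the edges at the terminals. Lemma~\ref{lem:Minors} then gives (b). If $Z=\emptyset$ and $\Sigma\neq\Sph$, then $\Gamma^\circ\subseteq G'$ has representativity at least $e(n^2)$. Now (b) follows from Theorem~\ref{thm:Universal}(i), applied to graphs with each edge subdivided once. The type $(\Sph)$ was treated at the start.

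Since $K_n$ is not a minor of $G$, it follows from (b) that $\kappa<n$ for each vortex. So no vortex is $(\kappa+1)$-rich.

\step{5}{Proof of (a).}
Fix a vortex. Starting from $\gamma_0$, alternately take a shortest porous sector and a shortest sector whose channel has a $(\kappa+1)$-twist. This greedy choice is in the spirit of \cite{Killing}. It stops after at most $2b$ sectors. Split the last elementary sector off each one taken. This divides $\Delta_h$ into at most $4b+1$ sectors, each of which is elementary, or is not porous, or has a channel with no $(\kappa+1)$-twist.

Let $A^*$ be the union of $A$ and the sets $S_i$ of the dividing rays, over all vortices. Let $U^*$ consist of $A^*$, the vertices of $G_0$ not in the interior of any $\Delta_h$, and the following vertices from each sector, according to the first case that applies.
\begin{itemize}
\item From an elementary sector, take nothing.
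\item From a sector that is not porous, take the vertices of $G_0$ that can be reached from $C_h$ within the sector, avoiding the two rays. These lie outside $\Delta_3$.
\item From any other sector, take the vertices of $G_0$ outside $\Delta_{s+2}$ and the set $W$ given by Lemma~\ref{lem:Strip} for its channel. Use $k=\kappa+1$ if the vortex is active, and $k=1$ otherwise.
\end{itemize}
In the first two cases, $A^*$ separates the omitted vertices from $U^*\setminus A^*$. Hence each edge of $\torso G{U^*}-A^*$ lies in the retained part of $G_0$ or in one of the strips.

Draw the plane graph $J_0$ of each strip in its sector, attached along $R_s$, with its path $v_0\dots v_t$ on a small circle around the hub. Complete this circle to a facial cycle. For an inactive vortex this draws everything. For an active vortex, replace each vertex of the cycle by a clique of size $\kappa+1$, and identify the clique at $v_j$ with the $j$-th set of the strip. Contracting the copies of each vertex gives a graph that contains the strip. So $\torso G{U^*}-A^*\in\U(\tau+1)$.

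Alternatively, concatenate over all strips of the vortex the sequences of bags
$$S_0,\quad S_0\cup S_1\cup\{o_1\},\quad S_1,\quad S_1\cup S_2\cup\{o_2\},\quad\dots,\quad S_t,$$
in the notation of Lemma~\ref{lem:Strip}, with perimeter vertices $v_0,o_1,v_1,o_2,\dots,v_t$. Once the edge $v_{j-1}v_j$ is moved into the vortex, the hub can be joined to $o_j$. This is a vortex of width at most $2\kappa+2$, which proves (a).

\step{6}{The components of $G-U^*$.}
Let $K$ be a component of $G-U^*$. Then $N(K)\setminus A^*$ is a clique in the almost embedded graph just constructed. By \cite[Theorem~1.1]{JW}, its size is bounded by a polynomial in $n$ and $d$. So $X:=A^*\cup N(K)$ has polynomial size, and $|N(K)|\leq\theta$.

Suppose that $K$ is heavy. Then $\beta(X)$ avoids $U^*$. Being connected, it lies in $I[i,j]\setminus V(C_h)$ for one sector $[i,j]$ from Step~5. For each $a\in[i,j]$, the set $\beta(X\cup S_a)$ lies on one side of the ray $\gamma_a$. It lies after the ray when $a=i$, and before it when $a=j$. So for some $a$,
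$$\beta(X\cup S_a)\subseteq I[a,j]\qquad\text{and}\qquad\beta(X\cup S_{a+1})\subseteq I[i,a+1]\enspace.$$
Then $\beta(X\cup S_a\cup S_{a+1})\subseteq I[a,a+1]$, which contradicts (L3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Structure}]
Let $f:=5\theta$. We show by induction on $|V(G)|$ that, for each set $Y$ of at most $4\theta$ vertices, there is a suitable decomposition in which $Y$ lies in a root bag. We also require that $Y$ lies in the set $A$ of that bag if the bag has more than $f(n)$ vertices.

This is trivial if $|V(G)|\leq4\theta$. Otherwise enlarge $Y$ to size $4\theta$, apply Lemma~\ref{lem:Local}, and take $U^*\cup Y$ as the root bag. For each component $K$ of $G-U^*$, the set $Y_K:=N(K)\cup(Y\cap V(K))$ has size at most $3\theta$. So $G[V(K)\cup N(K)]$ misses a vertex of $Y$, and induction applies to it with $Y_K$. Attach the resulting decompositions to the root. The cliques on the sets $Y_K$ add nothing to $\torso G{U^*}-Y$, and in the child bags they join only vertices that may be deleted.
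\end{proof}

\section{Constructions}
\label{sec:Constructions}

This section proves Corollary~\ref{cor:Width} and the last assertion of Theorem~\ref{thm:Main}. We start with two facts about the classes $\U(\tau)$. Both use the contraction argument of \cite[Lemma~3.4]{JW}. For the case $k=2$ of the first, compare \cite{SW,Killing}.

\begin{lemma}
\label{lem:Hadwiger}
\begin{enumerate}[(i)]
\item The largest complete graph in $\U(\Sph;k)$ is $K_{3k+1}$.
\item For each type $\tau$, the neighborhood of a vertex in a graph in $\U(\tau)$ induces a subgraph of bounded treewidth.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a model in a graph of type $\tau$, and let $k$ be the largest thickness (or $1$ if $p=0$). Call a branch set \emph{inner} if it meets one of the cliques, and \emph{outer} otherwise. In the underlying embedded graph, delete the unused vertices not on the cycles $F_i$, and contract each outer set to a vertex. Contract the remaining vertices of each inner set into the cycles, along edges of that set. In the resulting embedded graph $H_1$, the branch sets become connected sets. Adjacent ones meet or are joined by an edge, and each vertex lies in at most $k$ of them. So if some of these sets lie in a subgraph of treewidth $x$, they model a graph of treewidth less than $k(x+1)$.

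For (ii), take a model of a graph with a dominating vertex. Add a vertex in the face bounded by each $F_i$, adjacent to all of $F_i$. Every vertex of $H_1$ is now within distance $2$ of one of at most $p+1$ vertices. So $H_1$ has bounded treewidth \cite{Eppstein}, and (ii) follows.

For (i), blowing up a triangle of $K_4$ gives $K_{3k+1}$. Conversely, take a model of a complete graph with at least five vertices. By planarity there is an inner set, and there are at most three outer sets. The graph $H_2:=H_1[V(F_1)]$ is outerplanar, so there are at most $3k$ inner sets. We are done unless there are two outer sets. These lie in one face of $H_2$. The boundary of that face splits into two paths with common ends $u,v$, containing the neighbors of the first and of the second outer set respectively. Each inner set meets both paths, and so contains $u$ or $v$. The total is then at most $2k+3\leq3k+1$.
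\end{proof}

Both constructions below contain a cylindrical grid with many rings and columns. Consider a tree decomposition of such a graph whose torsos have no clique of size more than $\alpha$, where the grid has more than $\alpha$ rings. The unions of a ring and a column are connected and pairwise intersect, so some bag $B$ meets them all. Call $B$ \DEF{central}. A component $K$ of $G-B$ has at most $\alpha$ neighbors. It contains no column, since it would then also contain a ring that avoids $N(K)$. It follows that $K$ meets at most $\alpha$ columns.

\begin{lemma}
\label{lem:Lower}
If $\U(\Sph;k)\subseteq\C$, then $w(\C)\geq2k-5$.
\end{lemma}

\begin{proof}
Fix bounds on the genus and on the numbers of vortices and apex vertices, and let $w$ be the vortex width. Let $G$ be a large cylindrical grid with each vertex of the innermost ring replaced by a $k$-clique. Suppose that $G$ has a tree decomposition with these parameters. Its torsos have bounded clique size. Let $B$ be central for the grid formed by the other rings.

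In the almost embedding at $B$, let $A'$ consist of the apex vertices, one bag of each vortex, and the vertices of a maximal set of disjoint $K_{3,3}$ subgraphs of the embedded part. The size of $A'$ is bounded. So there are $2k+2$ consecutive columns that, together with their cliques, avoid $A'$. Let $Q$ be the union of the two middle cliques. This part of $G$ has $2k$ disjoint paths, each containing a vertex of $Q$ and a whole column. If $Q\not\subseteq B$, then $Q\subseteq V(K)\cup N(K)$ for some component $K$ of $G-B$, and each of the paths meets $N(K)$. In either case $\torso GB-A'$ has a clique of size $2k$.

Arrange the bags of the opened vortices in one line, and add a singleton bag for each other vertex. Each vertex of the clique occupies an interval of this line, and vertices with disjoint intervals are adjacent in the embedded part. Consider the bag in which the third interval ends. At most two intervals end before it. At most two start after it, as the embedded part now has no $K_{3,3}$ subgraph. Hence $w+1\geq2k-4$.
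\end{proof}

If $\U(\tau)\subseteq\C$, then every thickness in $\tau$ is at most $\kappa(\C)$. So the bounds in Corollary~\ref{cor:Width} follow from Theorem~\ref{thm:Structure} and Lemma~\ref{lem:Lower}. Lemma~\ref{lem:Hadwiger}(i) gives $\kappa$ for $K_t$-minor-free graphs. For these we may take $n=4t^2$ in Theorem~\ref{thm:Structure}, since $K_t$ has type $\tau$ whenever some thickness $k$ satisfies $3k+1\geq t$.

It remains to show that the loss of one in Theorem~\ref{thm:Main} is necessary. Start with the cylindrical grid with $r$ rings and $r$ columns, and let $a_j,b_j,c_j$ be the vertices of column $j$ on rings $1,2,3$. In each face $b_jb_{j+1}c_{j+1}c_j$, draw an $r\times r$ grid $\Pi_j$, and join its corners to the four vertices of the face by a planar matching. Finally join $a_j$ to every vertex of $\Pi_j$. Call this graph $G_r$.

\begin{lemma}
\label{lem:NoK8}
$G_r$ has no $K_8$ minor.
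\end{lemma}

\begin{proof}
Suppose that $G_r$ has a $K_8$-model. If a branch set lies in $\Pi_j$, then $K_8$ is a minor of the graph induced by $\Pi_j$ and $N(\Pi_j)$, with $N(\Pi_j)$ made a clique. This is impossible, since deleting $a_j$ and $b_j$ makes that graph planar. So we may contract the used vertices of each $\Pi_j$ into $N(\Pi_j)$ within their branch sets, and delete the rest. This creates only edges from $a_j$ to the four vertices of the face, and at most one of the diagonals $c_jb_{j+1}$ and $b_jc_{j+1}$.

The resulting graph is in $\U(\Sph;2)$. Indeed, replace rings $1$ and $2$ by a cycle of $2$-cliques, alternately $Q_j:=\{a_j,b_j\}$ and $Q'_j:=\{a_j,b_{j+1}\}$, in which copies of a vertex are to be contracted. Join $c_j$ to $Q'_{j-1}$ and $Q_j$. For the diagonal, join $c_j$ to $Q'_j$ or $c_{j+1}$ to $Q_j$. This contradicts Lemma~\ref{lem:Hadwiger}(i).
\end{proof}

\begin{theorem}
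\label{thm:PlusOne}
Let $\mathcal T$ be a finite set of types, let $a\geq0$, and let $r$ be sufficiently large. Consider a tree decomposition of $G_r$ in which each torso $T$ has a set $A$ of at most $a$ vertices such that $T-A$ is empty or in $\U(\tau)$ for some $\tau\in\mathcal T$. Then one of the graphs $T-A$ has a $K_{10}$ minor.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:Hadwiger}(ii), the cliques in the torsos have size at most some $\alpha$ that is independent of $r$. Let $B$ be a central bag, and let $A$ be its set of deleted vertices. Take a long run of consecutive columns that, together with their grids $\Pi_j$, avoid $A$.

Let $\Pi_j$ be in this run. Suppose that $B$ meets every union of a row and a column of $\Pi_j$. Then $B$ contains at least $r>\alpha$ neighbors of $a_j$, so $a_j\in B$. The intersections of these unions with $B$ form a bramble of order at least $r$ in the neighborhood of $a_j$ in $\torso{G_r}B-A$. This contradicts Lemma~\ref{lem:Hadwiger}(ii). So some component $K$ of $G_r-B$ contains a row and a column of $\Pi_j$, and hence all its rows and columns that avoid $N(K)$. In particular, the four corners of $\Pi_j$ are joined to $K$ by disjoint paths along the boundary of $\Pi_j$.

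Let $G^+$ be obtained from $G_r$ by making each component of $G_r-B$ complete. Then $\torso{G^+}B=\torso{G_r}B$. In $G^+$, each $\Pi_j$ in the run carries disjoint $b_j$--$c_{j+1}$ and $c_j$--$b_{j+1}$ paths. With the edge $a_ja_{j+1}$ these form a $3$-twist.

Divide the run into blocks of $\alpha+1$ columns, and contract the segment of each ring in each block. We obtain a large planar grid with a $3$-twist on the first three rows between every two consecutive columns. Take its concentric cycles as rings, starting with its boundary cycle. This shows that the grid has an arbitrarily large $3$-cylinder as a minor. Since $K_{10}$ has type $(\Sph;3)$, Lemma~\ref{lem:Minors}, with the empty frame, gives a $K_{10}$-model in $G^+-A$. Each branch set meets more than $\alpha$ of the original columns, and therefore meets $B$. The intersections of the branch sets with $B$ form a $K_{10}$-model in $\torso{G_r}B-A$.
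\end{proof}

By Lemma~\ref{lem:NoK8} and Theorem~\ref{thm:PlusOne}, the $K_8$-minor-free graphs cannot be described by types $\tau$ for which $\U(\tau)$ is itself $K_8$-minor-free. This completes the proof of Theorem~\ref{thm:Main}.

\end{document}
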